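\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calo}{\mathcal O}
\newcommand{\ho}{\hat{\mathcal O}}
\newcommand{\gq}{/\!/}
\newcommand{\tX}{\tilde X}
\newcommand{\tL}{\tilde L}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\title{Projective quotients by linear algebraic groups\\ and the necessity of gradings}
\author{Claude}
\date{Autonomous unpublished manuscript}

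\begin{document}
\maketitle

\section{Introduction}

Let a complex linear algebraic group $H$ act on a normal projective variety $X$, linearly with respect to an ample line bundle $L$. If $H$ is reductive, Mumford's geometric invariant theory (GIT) \cite{MFK} gives a projective categorical quotient $X\gq H$ of the semistable set $X^{ss}$, which contains a geometric quotient of the stable set $X^s$. When $X^s\neq\emptyset$ one can also blow up outside $X^s$ until every semistable point is stable, and so complete $X^s/H$ to a projective orbit space \cite{Ki2}. If $H$ is not reductive, the invariants need not be finitely generated, the map from $X^{ss}$ to the enveloping quotient need not be surjective \cite{DK}, and a categorical quotient need not exist \cite{ACH}.

Kirwan \cite{Ki} treated the first two difficulties for the groups $U=(\CC^+)^r$. Her main result \cite[Theorem 4.16]{Ki} gives a projective variety $\mathcal X$ with a linear $\CC^*$-action which has $X$ as one of its GIT quotients. Another of its quotients, related to $X$ by flips, has an open subset which maps onto a projective completion of the enveloping quotient. She went on to suggest \cite[Remarks 4.18 and 4.19]{Ki} that all the features of classical GIT should return when the unipotent radical is \emph{graded}, that is, when a one-parameter subgroup of $H$ acts on its Lie algebra with strictly positive weights.

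This suggestion led to the $\hat U$-theorem of B\'erczi, Doran, Hawes and Kirwan \cite{BDHK2,BDHK3}. It gives projective quotients for graded groups, under a condition on unipotent stabilisers and for linearisations twisted to lie near the lowest weight. In \cite{BDHK3} blow-ups are used to arrange the condition on stabilisers, and the open subset of $X$ which is retained is determined by the grading and by those blow-ups. The theory has since been extended to other base schemes, to relative situations and to stacks \cite{Mo,HHJ,CM}. All these results assume an internal or external grading.

Our purpose is to extend Kirwan's theorem to all linear algebraic groups, with a stronger conclusion, and to determine exactly which groups admit a projective orbit space after blowing up.

First, let $H$ be arbitrary, and suppose that the naively stable set $X^{ns}\supseteq X^s$ is nonempty, as it always is when $H$ is unipotent. We construct (Theorem \ref{thmA}) a blow-up $\tX\to X$ with centre outside $X^{ns}$, and an ample linearisation on $\tX$ with finitely generated invariants, giving a diagram
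$$
\begin{array}{ccccccc}
X^{ns}&\subseteq&\tX^{ss}&\subseteq&\tX=\mathcal X\gq_{\epsilon}\,\CC^*&\longrightarrow&X=\mathcal X\gq_{3/2}\,\CC^*\\
\downarrow&&\downarrow\\
X^{ns}/H&\subseteq&\tX\gq H.
\end{array}
$$
Here $\tX\gq H$ is projective, and $\tX^{ss}\to\tX\gq H$ is a surjective, affine, equidimensional \emph{categorical quotient}. Thus the flips of \cite{Ki} are replaced by one blow-up, the open subset becomes a semistable set, and the surjection becomes a quotient.

Secondly, we show (Theorem \ref{thmC}) that
\begin{quote}
\emph{every linear $H$-action with $X^s\ne\emptyset$ can be blown up outside $X^s$ so as to have a projective geometric quotient of a set containing $X^s$ if and only if the unipotent radical of $H$ is graded by a one-parameter subgroup of $H$.}
\end{quote}
For graded groups we allow any ample linearisation, retain the whole of its stable set, and obtain finite generation and the Hilbert--Mumford criterion on the blow-up (Theorem \ref{thmB}). For every other group there is an action on a projective space whose stable set lies in no normal $H$-variety with a complete geometric quotient. So the grading hypothesis in the $\hat U$-theorem is forced by the form of its conclusion. The obstruction is a characteristic class in Hodge cohomology which is not closed.

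We work over $\CC$. In \S2 we recall the definitions of stability and set up the blow-ups to be used. Arbitrary groups are treated in \S3 and graded groups in \S4. The converse is proved in \S5, and \S6 gives examples.

\section{Stable points and modifications}

\subsection{Stability for non-reductive actions}

Write $H=U\rtimes R$, where $U$ is the unipotent radical and $R$ is reductive, and fix a maximal torus $T$ of $R$. We do not assume that $H$ is connected. Varieties are irreducible and separated. As in \cite{Ki}, a \emph{geometric quotient} $q:Y\to Q$ is an affine surjective morphism whose fibres are the orbits, such that $\calo_Q=(q_*\calo_Y)^H$ and closed invariant subsets have closed images. Its fibres all have the same dimension, and $\CC(Q)=\CC(Y)^H$.

We call $Y\to Q$ a \emph{stable quotient} if it is a principal $U$-bundle $Y\to Y/U$ followed by a geometric quotient for an $R$-action with finite stabilisers.

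\begin{lemma}\label{split}
Over any affine open subset of $Q$, a stable quotient has the form $H\times_RZ=U\times Z\to Z/R$, where $Z$ is an affine $R$-variety with finite stabilisers.
\end{lemma}

\begin{proof}
We need an $R$-equivariant section of a principal $U$-bundle over an affine variety $Z$. Induction along the lower central series reduces us to the case when $U$ is a vector group. The sections then form a nonempty affine space under $\calo(Z)\otimes\mathrm{Lie}\,U$. The group $R$ acts rationally on this space, and has a fixed point by complete reducibility.
\end{proof}

Let $\ho_L(X)=\bigoplus_{k\ge0}H^0(X,L^k)$. For a homogeneous invariant $f$ of positive degree, let $X_f$ be the affine open set where $f\neq0$. Following \cite{DK,BDHK1}, we define $X^s\subseteq X^{ns}\subseteq X^{ss}$ as follows.
\begin{itemize}
\item $X^{ss}$ is the union of the $X_f$ for which $\calo(X_f)^H$ is finitely generated.
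\item $X^{ns}$ is the union of those for which $X_f\to\Spec\calo(X_f)^H$ is moreover a geometric quotient.
\item $X^s$ is the union of those for which this map is a stable quotient.
\end{itemize}
If $\ho_L(X)^H$ is finitely generated, then $X^{ss}$ is the union of all the $X_f$, and we put $X\gq H=\Proj\ho_L(X)^H$. If $H$ is unipotent then $X^{ns}\neq\emptyset$, by Rosenlicht's theorem and the fact that a nonzero invariant ideal contains a nonzero invariant.

\begin{defn}
$H$ is \emph{graded} if some one-parameter subgroup $\lambda$ of $T$ has only strictly positive weights on $\mathrm{Lie}\,U$. Equivalently, $0$ is not in the convex hull of the weights of $T$ on $\mathrm{Lie}\,U$.
\end{defn}

By summing $\lambda$ over the finite group $N_R(T)/T$ we may take it to be central in $R$. So this is the condition of having \lq internally graded unipotent radical' in \cite{BDHK3}. Reductive groups satisfy it vacuously.

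\subsection{Modifications and variation of GIT}

\begin{defn}
Let $W\subseteq X$ be a nonempty invariant open subset. A \emph{modification of $(X,L)$ away from $W$} is a normal projective $H$-variety $\tX$, together with an equivariant birational morphism $\pi:\tX\to X$ which is an isomorphism over $W$, and an ample linearisation
$$\tL=\pi^*L^k\otimes\calo(-E),$$
where $k>0$ and $E$ is an invariant effective Cartier divisor disjoint from $W$.
\end{defn}

Note that $\ho_{\tL}(\tX)^H$ is then a subalgebra of $\ho_L(X)^H$. The following standard construction (cf.\ \cite{Th}) puts a modification into the form used in \cite{Ki}.

\begin{prop}\label{master}
A modification $\pi$ is the blow-up of an invariant ideal which is trivial on $W$. There is a projective variety $\mathcal X$ with an ample linear action of $H\times\CC^*$ whose $\CC^*$-quotients, after twisting by $\delta$ times the standard character, are
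$$\mathcal X\gq_\delta\,\CC^*=\tX\quad(0<\delta<1),\qquad\mathcal X\gq_\delta\,\CC^*=X\quad(1<\delta<2).$$
For some $\epsilon\in(0,1)$ the linearisation induced at $\delta=\epsilon$ is a positive multiple of $\tL$.
\end{prop}

\begin{proof}
After replacing $\tL$ by a power, we may assume that $k>2$ and that $L^{k-2}$ and $\pi^*L^{k-2}(-E)$ are very ample. The sections of the second bundle form a subspace of $H^0(X,L^{k-2})$. Let $I$ be its base ideal. Then $I\calo_{\tX}=\calo(-E)$, and $\tX$ is the closure of the graph of this linear system, so it is the blow-up of $I$.

Let $\mathcal X$ be the blow-up of $X\times\PP^1$ along $I+(t)$, where $t$ is an affine coordinate on $\PP^1$, and let $\mathcal E$ be the exceptional divisor. The bundle $(L^{k-1}\boxtimes\calo(2))(-\mathcal E)$ is ample. For large $n$ the sections of its $n$th power have the weight decomposition
$$\bigoplus_{j=0}^{2n}t^j\,H^0\bigl(X,L^{(k-1)n}\otimes I^{\max(n-j,0)}\bigr).$$
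Taking $j=\delta n$ gives the result, with $\epsilon=1/k$.
\end{proof}

\subsection{Completions of the quotient}\label{models}

Let $W$ be $X^{ns}$ or $X^s$, assumed nonempty, and put $S=W/H$ and $d=\dim X-\dim S$. Cover $W$ by finitely many sets $X_{f_i}$ of the defining type, with the $f_i$ of equal degree. Write generators of $\calo(X_{f_i})^H$ as $g_{ij}/f_i^e$. The invariants $f_i^{e+1}$ and $f_ig_{ij}$ are sections of some $L^m$. Their common zero set is $X\setminus W$, and they embed the normal variety $S$ in a projective space. Let $Q_0\supseteq S$ be the normalisation of the closure of $S$, with its ample bundle $\calo(1)$.

A \emph{model} is a normal projective variety $Q$ with a birational morphism to $Q_0$. It is \emph{admissible} if this morphism is an isomorphism over $S$ and $Q$ has a very ample bundle
$$A=\calo(a)\otimes\calo(-F),$$
where $a>0$ and $F$ is an effective Cartier divisor disjoint from $S$. A normalised blow-up of an admissible model, with centre outside $S$, is again admissible. We use the following theorem of Raynaud and Gruson \cite[Premi\`ere partie, 5.2.2 and 5.7.10]{RG}.

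\begin{quote}
(RG) If a morphism of finite type $Y\to Q$ has fibres of dimension at most $n$ over a dense open subset of $Q$, then there is a blow-up of $Q$, with centre outside that subset, over which all fibres of the strict transform of $Y$ have dimension at most $n$.
\end{quote}

Applying (RG) with $n=0$ to the closure of a graph shows that any morphism from $S$ to a projective variety extends to an admissible model. We also use Chevalley's criterion: an equidimensional dominant morphism from a variety to a normal variety is universally open \cite[14.4.4]{EGA}.

For any model $Q$, let $\Gamma_Q$ be the normalised closure in $X\times Q$ of the graph of $X\dashrightarrow Q$, with projections $\pi$ and $q$. Then
\begin{equation}\label{base}
\pi^*L^m=q^*\calo(1)\otimes\calo(\Delta),
\end{equation}
where the base divisor $\Delta$ is invariant, effective and $q$-ample, and has support $\pi^{-1}(X\setminus W)$. If $Q$ is admissible then $\pi$ is an isomorphism over $W$.

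\section{Actions of arbitrary linear algebraic groups}

In this section $W=X^{ns}\ne\emptyset$. The map $W\to Q$ misses exactly those points of an admissible model whose fibres lie in $\Delta$. We will make it surjective by removing from $\Delta$ the largest possible divisor pulled back from $Q$.

\subsection{The vertical part of the base divisor}

Valuations will be real-valued and trivial on $\CC$. We write $w|v$ if $w$ extends $v$. The value of a valuation on an ideal, a Cartier divisor or a section of a line bundle is computed at its centre.

\begin{lemma}\label{content}
Let $V$ be a normal affine variety, let $Z\to\PP^d\times V$ be a finite surjective morphism of varieties, and let $J\subseteq\calo_Z$ be a nonzero ideal. There are an integer $k>0$ and an ideal $\mathfrak a\subseteq\calo(V)$ such that, for every valuation $v$ of $\CC(V)$ with centre on $V$, the minimum of $w(J)$ over all $w|v$ is attained and equals $v(\mathfrak a)/k$. If the fibre $Z_t$ is not contained in the zero set of $J$, then $\mathfrak a$ does not vanish at $t$.
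\end{lemma}

\begin{proof}
Choose finitely many sections $b$ generating a twist $J(e)$. By normality, each has minimal polynomial $b^n+a_1b^{n-1}+\dots+a_n$, where $a_j$ is a form of degree $je$ on $\PP^d$ with coefficients in $\calo(V)$. For a valuation $w_0$ of $\CC(\PP^d\times V)$ extending $v$, the Newton polygon gives
$$\min_{w|w_0}w(b)=\min_j w_0(a_j)/j.$$
Now $w_0(a_j)$ is at least the minimum of $v$ on the coefficients of $a_j$, with equality for the Gauss extension of $v$. Let $k$ be divisible by all the $j$, and let $\mathfrak a$ be generated by the $(k/j)$th powers of the coefficients of the $a_j$, for all $b$ and $j$. This proves the formula. If some $b$ is nonzero at a point of $Z_t$, then one of its $a_j$ is nonzero there, which proves the last assertion.
\end{proof}

For a valuation $v$ of $\CC(S)$, put
$$c(v)=\inf_{w|v}w(\Delta),$$
where $w$ runs over valuations of $\CC(X)$. This does not depend on the model. It is a version of the non-archimedean minimal norm on an orbit, which for reductive groups was studied by Burnol \cite{Bu}.

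\begin{prop}\label{cartier}
The infimum is always attained. There are an admissible model $Q$ and an effective $\QQ$-Cartier divisor $C$ on $Q$, disjoint from $S$, such that $c(v)=v(C)$ for all $v$.
\end{prop}

\begin{proof}
Start with an admissible model $Q$ on which $Q\setminus S$ is the support of an effective Cartier divisor $D$.

\emph{Step 1: a bound for $c$.} By (RG) there is a model $Q'\to Q$, not necessarily admissible, such that all fibres of $\Gamma_{Q'}\to Q'$ have dimension $d$. Over small affine open sets $V\subseteq Q'$, a linear projection makes $\Gamma_{Q'}$ finite over $\PP^d\times V$. Lemma \ref{content}, applied to $J=\calo(-\Delta)$, shows that the infimum is attained and equals $v(\mathfrak a)/k$ for $v$ centred on $V$.

Since $W\to S$ is universally open, the closure of the graph contains $W\times_QQ'$. So no fibre over a point above $S$ lies in $\Delta$, and the zeros of $\mathfrak a$ lie over $D$. Hence there is an integer $n>0$ with
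$$c(v)\le n\,v(D)\quad\text{for all }v.$$

\emph{Step 2: a local formula on an admissible model.} Let $\Theta$ be the blow-up of $\Gamma_Q$ along the scheme-theoretic intersection of $\Delta$ and $nq^*D$. On $\Theta$ we have
$$\Delta=D_0+\Delta',\qquad nq^*D=D_0+D',$$
where all the divisors are effective and Cartier, and $\Delta'\cap D'=\emptyset$. Since $w(D_0)=\min(w(\Delta),n\,v(D))$ for $w|v$, Step 1 gives
\begin{equation}\label{trunc}
c(v)=\min_{w|v}\,\bigl(n\,v(D)-w(D')\bigr).
\end{equation}
Over $S$, the open set $\Theta\setminus\Delta'$ is $W$. By (RG) we can replace $Q$ by a higher admissible model, and $\Theta$ by its strict transform, so that all fibres of $\Theta\setminus\Delta'\to Q$ have dimension at most $d$. We pull back all the divisors, so (\ref{trunc}) still holds.

We claim that each $t\in Q$ has an affine neighbourhood $V$ with an ideal $\mathfrak a$, trivial on $V\cap S$, such that $c(v)=v(\mathfrak a)/k$ for some fixed $k$ and all $v$ centred on $V$. If the fibre $D'_t$ is empty, take $\mathfrak a=\calo(-nD)$.

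Otherwise, choose $d+1$ sections of a very ample bundle on $\Theta$ with no common zero on the closure of $(\Theta\setminus\Delta')_t$. They define a quasi-finite morphism from an open neighbourhood $\Theta^\circ$ of $D'_t$ to $\PP^d\times Q$. As $D'$ is proper over $Q$, there is an affine neighbourhood $V$ of $t$ with $D'|_V\subseteq\Theta^\circ$. By Zariski's main theorem, $\Theta^\circ|_V$ is open in a variety $Z$ which is finite over $\PP^d\times V$, and this finite map is surjective by dimension.

Being proper over $V$, the divisor $D'|_V$ is closed in $Z$. It is therefore a Cartier divisor on $Z$, and $nD-D'$ is effective there. The number $w(D')$ is the same on $Z$ as on $\Theta$, because both values are zero unless $w$ is centred on the common open set $\Theta^\circ|_V$. The claim now follows from (\ref{trunc}) and Lemma \ref{content}, applied to $J=\calo_Z(D'-nD)$.

\emph{Step 3: gluing.} Cover $Q$ by finitely many such $V$. Extend each $\mathfrak a$ to an ideal on $Q$ which is trivial on $S$, and take the normalised blow-up of the product of these ideals. Over each $V$ we obtain an effective $\QQ$-Cartier divisor $C$ with $c(v)=v(C)$. These divisors agree on overlaps, since divisorial valuations take the same values on them.
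\end{proof}

\subsection{Categorical quotients}

\begin{theorem}\label{thmA}
Let a linear algebraic group $H$ act linearly on a normal projective variety $X$ with respect to an ample line bundle $L$, and suppose that $X^{ns}\neq\emptyset$. There is a modification $(\tX,\tL)$ away from $X^{ns}$ with the following properties.
\begin{enumerate}
\item[(i)] The algebra $\ho_{\tL}(\tX)^H$ is finitely generated, and $\tX\gq H$ is a normal projective completion of $X^{ns}/H$.
\item[(ii)] The morphism $\tX^{ss}\to\tX\gq H$ is surjective, affine, equidimensional and universally open, and it is a categorical quotient. The inverse image of $X^{ns}/H$ is $X^{ns}$.
\item[(iii)] The varieties $\tX$ and $X$ are GIT quotients of one projective variety by $\CC^*$, as in Proposition \ref{master}.
\end{enumerate}
Moreover $\tX$ can be chosen so that any given morphism from $X^{ns}/H$ to a projective variety extends to $\tX\gq H$.
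\end{theorem}

\begin{proof}
Take $Q$ and $C$ from Proposition \ref{cartier}. Its conclusion persists on higher admissible models. For a divisorial valuation $w$ of $\Gamma_Q$ with restriction $v$ we have $w(\Delta)\ge v(C)$, so $\Delta-q^*C$ is effective. Let $Y\subseteq\Gamma_Q$ be the complement of its support. Since $\Delta-q^*C$ is $q$-ample, $Y$ is affine over $Q$. Over $S$ it equals $W$.

Each point $t\in Q$ is the centre of some valuation $v$. An extension $w$ with $w(\Delta)=c(v)$ has its centre on $Y$, above $t$. Hence $Y\to Q$ is surjective.

On passing to a higher admissible model, $Y$ is replaced by its inverse image, which is the normalisation of the main component of the base change. By (RG) we may therefore assume that $Y\to Q$ is equidimensional, and that the given morphism extends to $Q$. Then $Y\to Q$ is universally open.

Put $\tX=\Gamma_Q$. Choose $j>0$ with $jC$ Cartier, and for large $N$ put
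$$\tL=\calo\bigl(j(\Delta-q^*C)\bigr)\otimes q^*A^N .$$
This bundle is ample. By (\ref{base}) it equals $\pi^*L^{maN}(-E)$, where
$$E=(aN-j)\Delta+Nq^*F+jq^*C,$$
so $(\tX,\tL)$ is a modification away from $W$.

Regard $A$ as a divisor. An invariant section of $\tL^n$ is a function $\phi\in\CC(X)^H=\CC(Q)$ such that
$$q^*(\mathrm{div}\,\phi+nNA)+nj(\Delta-q^*C)\ge0.$$
Every prime divisor of $Q$ is dominated by a prime divisor of $Y$, so this condition is equivalent to $\mathrm{div}\,\phi+nNA\ge0$. Hence
$$\ho_{\tL}(\tX)^H=\bigoplus_{n\ge0}H^0(Q,A^{nN}),\qquad\tX\gq H=Q,\qquad\tX^{ss}=Y.$$

It remains to show that the quotient is categorical. Let $\psi:Y\to Z$ be an invariant morphism to a variety. The map $Y\times_QY\to Q$ is open, so $W\times_SW$ is dense in $Y\times_QY$. Therefore $\psi$ is constant on all fibres of $q$. The image of $(q,\psi)$ in $Q\times Z$ is closed, because its inverse image under the open surjection $Y\times Z\to Q\times Z$ is the graph of $\psi$. This image is irreducible and maps bijectively to the normal variety $Q$. By Zariski's main theorem it is the graph of a morphism $Q\to Z$, through which $\psi$ factors uniquely.
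\end{proof}

\begin{rem}
The last assertion of the theorem applies to $\Proj$ of any finitely generated graded algebra of invariants with no common zero on $X^{ns}$. So $\tX^{ss}$ can be made to map onto any such completion, as in the diagrams following \cite[Theorem 4.16]{Ki}.
\end{rem}

\section{Actions of graded groups}

In this section $H$ is graded by a central one-parameter subgroup $\lambda$ of $R$, and $W=X^s\neq\emptyset$. No condition is placed on the weights of $\lambda$ on $L$.

\subsection{Extending the quotient}

We first extend the quotient by $R$. We then use $\lambda$ to cancel the poles of the transition functions of the $U$-bundle, as in the familiar degeneration of a filtered bundle to its associated graded bundle.

\begin{prop}\label{extend}
The quotient $W\to S$ extends to a stable quotient $q:Y\to Q$, where $Y$ is a variety and $Q$ is an admissible model.
\end{prop}

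\begin{proof}
Choose a finite-dimensional $R$-module of $U$-invariant sections of a power of $L$ which contains powers of the $f_i$ and the numerators of generators of each $\calo(X_{f_i})^U$. It embeds $W/U$ equivariantly in a projective space $\PP$, with $X_{f_i}/U$ closed in $\PP_{f_i}$. Hence $W/U\subseteq\PP^{s,R}$.

By \cite{Ki2} there is a blow-up $\tilde\PP\to\PP$, which is an isomorphism over $\PP^{s,R}$, such that $\tilde\PP^{s,R}\supseteq\PP^{s,R}$ has a projective geometric quotient. (The construction is canonical, so it applies when $R$ is disconnected.) The closure of $W/U$ in $\tilde\PP^{s,R}$ has a projective geometric quotient containing $S$. Pull it back to an admissible model $Q$ on which $Q\setminus S$ is the support of an effective Cartier divisor $D$, and take the reduced structure. Since $R$ is linearly reductive, we get a geometric $R$-quotient $Z\to Q$ with finite stabilisers which extends $W/U\to S$. The closure of $W/U$ in $Z$ is invariant and has closed image, so it is all of $Z$.

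Cover $Q$ by finitely many affine open sets $Q_i$ on which $D$ has an equation $d_i$. Let $Z_i$ be the inverse image of $Q_i$, and let $Z_i^\circ=\{d_i\ne0\}\subseteq Z_i$. By Lemma \ref{split} there are $R$-equivariant sections $s_i:Z_i^\circ\to W$. On overlaps $s_j=u_{ij}s_i$, where $u_{ij}$ takes values in $U$ and satisfies $u_{ij}(rz)=ru_{ij}(z)r^{-1}$. For $n>0$ define
$$\psi_i:U\times Z_i^\circ\to W|_{Q_i\cap S},\qquad\psi_i(u,z)=u\,s_i\bigl(\lambda(d_i(z))^nz\bigr).$$
As $\lambda$ is central in $R$ and $d_i$ is invariant, $\psi_i$ is an $H$-equivariant isomorphism. The transition maps are
$$\psi_i^{-1}\psi_j(u,z)=\bigl(u\cdot\lambda(d_j)^nu_{ij}(z)\lambda(d_j)^{-n},\ \lambda(d_j/d_i)^nz\bigr).$$
Take exponential coordinates on $U$ which are weight vectors for $\lambda$. The coordinates of $u_{ij}$ are regular away from $d_j=0$, and the conjugation multiplies each of them by a positive power of $d_j^n$. So for large $n$ all the transition maps extend regularly over $Q_i\cap Q_j$. The cocycle identities persist by density, and the varieties $U\times Z_i$ glue to give $Y$.
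\end{proof}

\subsection{A completion of the group}

Call a point \emph{numerically unstable} if some $H$-translate of it is unstable for $T$. All invariants of positive degree vanish at such a point.

In what follows we may replace $H$ by a finite central extension acting through $H$. This changes neither the invariants nor the notions of stability, and the kernel acts trivially on any modification $(\tX,\tL)$.

\begin{lemma}\label{Hbar}
After such a replacement, there is a representation $H\to\End V$ which is a closed embedding and has the following property. Let $\overline H$ be the closure of $H$ in $\PP(\End V\oplus\CC)$, with $H$ acting by left multiplication on $\End V$ and trivially on $\CC$. Then every point of $\overline H\setminus H$ is numerically unstable.
\end{lemma}

\begin{proof}
Let $x_0$ be the last homogeneous coordinate. For any closed embedding of this kind, an $R$-invariant form restricts on the closure $\overline R$ of $R$ to a multiple of a power of $x_0$. By the classical Hilbert--Mumford criterion, all points of $\overline R\setminus R$ are therefore numerically unstable. If $U$ is trivial we are done, using a faithful representation in some $SL(V)$.

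Suppose that $U$ is nontrivial. Twisting a faithful $R$-module by a large power of $\det\mathrm{Lie}\,U$ gives a faithful $R$-module $V_1$ with positive $\lambda$-weights. Let $b$ be the weight of $\det V_1$ and choose $N>b$. Replace $H$ by
$$\{(h,s)\in H\times\CC^*:s^N=\det(h|V_1)\},$$
and replace $\lambda$ by $t\mapsto(\lambda(t^N),t^b)$. The character $\chi(h,s)=s$ has weight $b$.

Let $V_0$ be the dual of a finite-dimensional submodule of $\calo(H/R)$ which contains $1$ and generates the algebra, and let $v_0\in V_0$ be evaluation at the base point. Then $R$ fixes $v_0$, the map $u\mapsto uv_0$ is a closed embedding, and its image spans $V_0$. Since $\lambda(t)uv_0\to v_0$ as $t\to0$, we have $V_0=\CC v_0\oplus V_0^+$, where $V_0^+$ is a submodule whose weights are at least $N$. Put
$$V=(\chi^{-1}\otimes V_0)\oplus V_1,\qquad V^+=(\chi^{-1}\otimes V_0^+)\oplus V_1.$$
All weights on $V^+$ are positive. The algebra generated by the matrix entries of $V$ contains $\chi^{-1}$ and $\chi^N=\det V_1$. It therefore contains $\calo(R)$ and the coordinates of $hv_0\in V_0$. So $H\to\End V$ is a closed embedding.

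Let $[\xi:0]\in\overline H$, and let $\xi_{00}$ be the scalar by which $\xi$ acts on $V/V^+$. If $\xi_{00}=0$, then $\xi(V)\subseteq V^+$, so $\lambda(t)\xi\to0$ and the point is unstable.

On the open subset of $\overline H$ where $\xi_{00}\neq0$, the formula $\xi v_0/\xi_{00}$ defines a $U$-equivariant morphism to the closed orbit $Uv_0\cong U$. This open subset is thus the product of $U$ with the fibre over $v_0$. Since $H=U\times R$ is dense in it, that fibre lies in $\overline R$. So if $\xi_{00}\ne0$, a translate of $[\xi:0]$ lies in $\overline R\setminus R$.
\end{proof}

\subsection{Geometric quotients}

\begin{theorem}\label{thmB}
Let a graded group $H$ act linearly on a normal projective variety $X$ with respect to any ample linearisation $L$ for which $X^s\ne\emptyset$. There is a modification $(\tX,\tL)$ away from $X^s$ such that $\ho_{\tL}(\tX)^H$ is finitely generated,
$$X^s\subseteq\tX^s=\tX^{ss}=\bigcap_{h\in H}h\tX^{ss,T}=\bigcap_{h\in H}h\tX^{s,T},$$
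and the projective variety $\tX\gq H$ is a geometric quotient of $\tX^s$. If $X$ is nonsingular, then $\tX$ can be taken nonsingular.
\end{theorem}

\begin{proof}
We use the following case of \cite[Proposition 2.18]{MFK}. If $R$ acts with finite stabilisers on an affine variety $Z$, and $Z'\to Z$ is projective and equivariant, then all points of $Z'$ are stable for any ample linearisation.

\emph{Step 1: a completion of $Y$.} Take $Y\to Q$ from Proposition \ref{extend}. Let $\mathcal A$ be the homogeneous coordinate ring of $\overline H$, and put
$$\overline Y=\Proj_Q\,(\mathcal A\otimes q_*\calo_Y)^H,$$
where invariants are taken for the right action on $\overline H$. Over an affine open set where $Y=H\times_RZ$, this is the geometric quotient $(\overline H\times Z)/R$. So $\overline Y$ is a projective variety, with an $H$-action coming from left multiplication, and $Y$ is its dense open subset $\{x_0\ne0\}$. A suitable power $x_0^k$ defines an invariant Cartier divisor $\Delta_Y$ which is ample over $Q$. For large $N$ the bundle
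$$M=\calo(\Delta_Y)\otimes q^*A^N$$
is ample.

The equivariant maps $\overline H\to\overline Y$ given by $x\mapsto[x,z]$ cover $\overline Y$ and pull $M$ back to $\calo(k)$. By Lemma \ref{Hbar}, all points outside $Y$ are numerically unstable. On the other hand, $Y$ is covered by finitely many sets $\overline Y_f$ with $f=x_0^k\,q^*\sigma$ and $\sigma\in H^0(Q,A^N)$. Each has the form $H\times_RZ$ by Lemma \ref{split}.

\emph{Step 2: the modification.} Let $\tX$ be the normalised closure of the diagonal copy of $W$ in $X\times\overline Y$. If $X$ is nonsingular, replace $\tX$ by its functorial resolution \cite[Chapter 3]{Ko}, which is equivariant and leaves $W$ unchanged. Let $\pi$ and $\phi$ be the projections to $X$ and $\overline Y$. There is an ample linearisation
$$L'=(\pi^*L\otimes\phi^*M)^e(-E_1),$$
with $e>0$ and $E_1$ invariant, effective and disjoint from $W$.

The variety $\tX$ maps to $\Gamma_Q$, and (\ref{base}) gives
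$$\phi^*M=\pi^*L^{maN}\bigl(-(aN\Delta+Nq^*F-\phi^*\Delta_Y)\bigr).$$
The support of $\Delta$ is all of $\tX\setminus W$, so the divisor in the inner brackets is effective if $N$ was chosen large enough. Hence, for every $N'>0$,
$$\tL=\phi^*M^{N'}\otimes L'$$
defines a modification away from $W$. We take $N'$ large.

\emph{Step 3: stability.} Finitely many one-parameter subgroups of $T$ suffice to destabilise all the $T$-unstable points of $\overline Y$. Their Hilbert--Mumford weights for $L'$ are bounded on $\tX$. So for large $N'$ all points outside $\phi^{-1}(Y)$ are numerically unstable for $\tL$.

If $\overline Y_f=H\times_RZ$, then $\phi^{-1}(\overline Y_f)=H\times_RZ'$ with $Z'$ projective over $Z$. Thus $Z'$ is covered by finitely many affine sets $Z'_g$, where
$$g\in H^0(Z',L'^n)^R=H^0\bigl(\phi^{-1}(\overline Y_f),L'^n\bigr)^H.$$
For large $N'$, each $f^{nN'}g$ extends to an invariant section of $\tL^n$ whose nonvanishing set is exactly $H\times_RZ'_g$. So all points of $\phi^{-1}(Y)$ are stable. A stable point has finite $T$-stabiliser and a closed $T$-orbit in some $\tX_f$, so it is $T$-stable. This proves the displayed equalities in the theorem.

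\emph{Step 4: the invariants.} Let $\tilde q:\tX^s\to\tilde Q$ be the geometric quotient. Locally over $Q$ it has target $Z'/R$, which is projective over $Z/R$. So $\tilde Q$ is complete. As in \S\ref{models}, finitely many invariant sections of some $\tL^l$ embed $\tilde Q$ in a projective space.

The sheaves $\mathcal F_i=(\tilde q_*\tL^i)^H$ are coherent by Lemma \ref{split}. Restriction to $\tX^s$ embeds $\ho_{\tL}(\tX)^H$ in
$$\bigoplus_{0\le i<l}\ \bigoplus_{n\ge0}H^0(\tilde Q,\mathcal F_i(n)),$$
which is a finite module over the algebra generated by the chosen sections. Hence $\ho_{\tL}(\tX)^H$ is finite over that algebra, and in particular finitely generated. Its $\Proj$ is covered by the spectra of the rings $\calo(\tX_f)^H$ for the chosen sections $f$, so it equals $\tilde Q$.
\end{proof}

\section{The necessity of a grading}

\subsection{Characteristic classes which are not closed}

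We use Hodge and de Rham cohomology of smooth stacks as defined in \cite{To}. Call a class in $H^j(\Omega^p)$ \emph{closed} if it lies in the image of $\mathbb H^{p+j}(\Omega^{\ge p})$. Pullbacks of closed classes are closed. The Hodge--de Rham spectral sequence degenerates exactly when all classes are closed, and this is the case on a nonsingular projective variety.

It is known that degeneration holds for the classifying stacks of parabolic subgroups of reductive groups \cite{To}, and that it fails for $B\CC^+$ \cite{KP}. We need its failure for every solvable group which is not graded.

\begin{prop}\label{hodge}
If $P$ is a connected solvable group which is not graded, then some class in the Hodge cohomology of $BP$ is not closed.
\end{prop}

\begin{proof}
Let $T$ be a maximal torus of $P$, let $\mathfrak p=\mathrm{Lie}\,P$, and let $\mathfrak n$ be the Lie algebra of the unipotent radical, with weights $\beta_1,\dots,\beta_r$. Bott's formula (\cite{Bo}, \cite[Corollary 2.2]{To}) gives
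$$H^{p+i}(BP,\Omega^p)=H^i(P,\Sym^p\mathfrak p^*)=H^i(\mathfrak n,\Sym^p\mathfrak p^*)^T.$$
Taking Euler characteristics of the complexes $(\Lambda^\bullet\mathfrak n^*\otimes\Sym^p\mathfrak p^*)^T$, we find
$$\sum_{p,i}(-1)^iz^p\dim H^{p+i}(BP,\Omega^p)=(1-z)^{-\dim T}\,\Phi(z),$$
where $\Phi(z)$ is the weight zero part of the power series
$$\prod_{k=1}^r\frac{1-e^{-\beta_k}}{1-ze^{-\beta_k}}=\prod_{k=1}^r\Bigl(1+(1-z^{-1})\sum_{n\ge1}z^ne^{-n\beta_k}\Bigr).$$

Suppose that all classes are closed. The map $BP\to BT$ has a section, so it is injective on Hodge cohomology. It is an isomorphism on de Rham cohomology, since on each term of the nerves it is a bundle of affine spaces. Both spectral sequences degenerate and are finite-dimensional in each degree, so the map is an isomorphism on Hodge cohomology. Hence $\Phi=1$.

As $P$ is not graded, the pointed rational cone
$$K=\Bigl\{n\in\RR^r_{\ge0}:\sum_kn_k\beta_k=0\Bigr\}$$
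is nonzero. On the relative interior $F^\circ$ of a face $F$ of $K$, the number $s(F)$ of nonzero coordinates is constant. Therefore
$$\Phi(z)=\sum_F(1-z^{-1})^{s(F)}\,\sigma_{F^\circ}(z),\qquad\text{where}\quad\sigma_\Xi(z)=\sum_{n\in\Xi\cap\ZZ^r}z^{n_1+\dots+n_r}.$$
Stanley's reciprocity theorem \cite{St} says that $\sigma_{F^\circ}(z)=(-1)^{\dim F}\sigma_F(z^{-1})$ as rational functions. Since $\sigma_F(0)=1$, Euler's relation for the nonzero cone $K$ gives
$$\lim_{z\to\infty}\Phi(z)=\sum_F(-1)^{\dim F}=0.$$
This contradicts $\Phi=1$.
\end{proof}

\subsection{Extending characteristic classes}

The action on a variety with a geometric quotient need not be proper, so a principal bundle may acquire several different extensions near a boundary point. We deal with this by averaging over them. We use Seshadri's theorem \cite[Theorem 6.1]{Se}, in the following form.

\begin{quote}
If a connected group $G$ acts with finite stabilisers on a normal variety, then that variety has a finite normal $G$-equivariant Galois cover $Y'$, whose Galois group commutes with $G$, such that $Y'$ is a Zariski locally trivial principal $G$-bundle over a normal irreducible scheme $Z'$ of finite type. The scheme $Z'$ need not be separated.
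\end{quote}

\begin{prop}\label{average}
Let $W\to S$ be a principal $H$-bundle of nonsingular quasi-projective varieties. Suppose that $W$ is an invariant open subset of a normal $H$-variety $Y$ with a geometric quotient $Y\to Q$, where $Q$ is complete. Let $P$ be a Borel subgroup of the identity component of $H$, and let $\overline\Sigma$ be a nonsingular projective completion of $\Sigma=W/P$. Then the pullback to $\Sigma$ of any $\alpha\in H^j(BP,\Omega^p)$ extends to $H^j(\overline\Sigma,\Omega^p)$. In particular, it is closed.
\end{prop}

\begin{proof}
\emph{Step 1: a cover.} Embed $H$ in $G=SL(l;\CC)$. The normal variety $Y_G=G\times_HY$ has finite stabilisers, and its orbits are the fibres of $Y_G\to Q$. Let $Y'\to Z'$ be given by Seshadri's theorem, with Galois group $\Lambda$. The fibres of $Z'\to Q$ are the $\Lambda$-orbits, and $\CC(Z')^\Lambda=\CC(Q)$.

Let $Q'$ be the normalisation of $Q$ in $\CC(Z')$. This is a complete variety with $Q'/\Lambda=Q$. The natural map $\rho:Z'\to Q'$ is birational and quasi-finite, so it is a Zariski local isomorphism by Zariski's main theorem. It is surjective, and the stabiliser $\Lambda_t$ of a point $t\in Q'$ acts transitively on $\rho^{-1}(t)$.

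Over $S$ the map $Y_G\to Q$ is a principal bundle. By descent $Z'$ is finite over $S$ there, so $\rho$ is an isomorphism over $S$. The equivariant map $Y'\to G/H$ reduces $Y'\to Z'$ to a principal $H$-bundle, which over $S$ is the pullback of $W$.

\emph{Step 2: an average.} Let $\rho_!$ be the exact left adjoint of $\rho^{-1}$ on Zariski sheaves of $\QQ$-vector spaces. The stalk of $\rho_!\QQ$ at $t$ has basis $\rho^{-1}(t)$. We claim that
$$\mu(t)=\frac1{|\rho^{-1}(t)|}\sum_{z\in\rho^{-1}(t)}[z]$$
defines a global section of $\rho_!\QQ$.

Choose a local section $\sigma$ of $\rho$ near $t$, and consider
$$|\Lambda_t|^{-1}\sum_{\gamma\in\Lambda_t}[\gamma\sigma\gamma^{-1}].$$
As $Q'$ is separated, $\Lambda_{t'}\subseteq\Lambda_t$ for all $t'$ near $t$. The germ of this section at such a point $t'$ is $\Lambda_{t'}$-invariant, and its coefficients have sum $1$. By transitivity it equals $\mu(t')$, which proves the claim.

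\emph{Step 3: extension on an alteration.} Choose a component of $\Sigma\times_QQ'$ dominating $\Sigma$. Let $Z$ be a nonsingular projective variety birational to it, with morphisms $f:Z\to\overline\Sigma$ and $Z\to Q'$. Put
$$Z^\circ=f^{-1}(\Sigma),\qquad\hat Z=Z\times_{Q'}Z'.$$
The projection $\hat\rho:\hat Z\to Z$ is a local isomorphism, and an isomorphism over $Z^\circ$. The scheme $\hat Z$ carries a principal $H$-bundle, which over $Z^\circ$ has the reduction to $P$ pulled back from $W\to\Sigma$.

This reduction is a rational section of the associated bundle with projective fibre $H/P$. Now $\hat Z$ is covered by finitely many open sets, each identified with an open subset of $Z$. After replacing $Z$ by a higher nonsingular projective model, we may assume that the section is regular on each of them. We then have a principal $P$-bundle on $\hat Z$, and so a class
$$\hat\alpha\in H^j(\hat Z,\Omega^p)=\Ext^j(\hat\rho_!\QQ,\Omega^p_Z),$$
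where $\Ext$ is taken in sheaves of $\QQ$-vector spaces. The section $\mu$ pulls back to a map $\QQ\to\hat\rho_!\QQ$ which is the identity over $Z^\circ$. Composing with $\hat\alpha$ gives a class $\beta\in H^j(Z,\Omega^p)$ whose restriction to $Z^\circ$ is $f^*(\alpha|_\Sigma)$.

\emph{Step 4: the trace.} The map $f$ is a generically finite surjection of nonsingular projective varieties. Grothendieck duality gives a trace $Rf_*\Omega^p_Z\to\Omega^p_{\overline\Sigma}$, whose composition with $f^*$ is multiplication by $\deg f$. So the trace of $\beta/\deg f$ extends $\alpha|_\Sigma$.
\end{proof}

\subsection{The classification}

To transfer Proposition \ref{hodge} to a variety, we approximate the classifying stack by an open subset of a representation. Approximations of classifying stacks are used in a similar way, in positive characteristic, in \cite{ABM}.

\begin{lemma}\label{approx}
For every $H$ and $n$ there are an $H$-module $V$ and an invariant open subset $W\subseteq V$, with complement of codimension greater than $n$, such that $W$ is a principal $H$-bundle over a quasi-projective variety and $W\subseteq\PP(V\oplus\CC)^s$.
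\end{lemma}

\begin{proof}
By Chevalley's theorem, $H$ is the stabiliser of a line in a representation of a general linear group $G_0$. If $\chi$ is the character of this line, then $h\mapsto(h,\chi(h)^{-1})$ makes $H$ the stabiliser of a vector in a representation of the reductive group $G_0\times\CC^*$. Embed this group in $G=SL(l;\CC)$. Then $G/H$ is quasi-affine.

Let $V$ be the space of $l\times l'$ matrices, with $l'$ large, and let $W$ consist of those of rank $l$. For a maximal minor $f$ we have $V_f\cong G\times V'$ with $V'$ affine. So $V_f$ is a principal $H$-bundle over a quasi-affine variety. It is therefore covered by sets $V_{fg}$, with $g$ an $H$-invariant polynomial, which are principal $H$-bundles over affine varieties. Homogenising $fg$ and multiplying by the last coordinate shows that these sets are stable.
\end{proof}

\begin{theorem}\label{thmC}
The following conditions on a complex linear algebraic group $H$ are equivalent.
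\begin{enumerate}
\item[(a)] $H$ is graded.
\item[(b)] Every ample linear action of $H$ on a normal projective variety $X$ with $X^s\neq\emptyset$ has a modification away from $X^s$ with all the properties in Theorem \ref{thmB}.
\item[(c)] For every linear action of $H$ on a projective space $X$ with $X^s\ne\emptyset$, the set $X^s$ embeds equivariantly as an open subset of a normal $H$-variety which has a complete geometric quotient.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{thmB} shows that (a) implies (b), and (b) clearly implies (c).

Suppose that $H$ is not graded. Let $P\supseteq T$ be a Borel subgroup of its identity component. Since $P$ contains $U$, it is not graded either. By Proposition \ref{hodge}, there is a class $\alpha\in H^j(BP,\Omega^p)$ which is not closed. Take $W\subseteq V$ from Lemma \ref{approx}, with $n=p+j+2$, and put $\Sigma=W/P$.

The map $[V/P]\to BP$ has a section, so the pullback of $\alpha$ to $[V/P]$ is not closed. Restriction from $[V/P]$ to $\Sigma$ is an isomorphism on $H^i(\Omega^k)$ for all $k$ and all $i\le p+j+1$. Indeed, this holds on each nonsingular term $V\times P^e$ of the nerve, because local cohomology of a vector bundle vanishes in degrees less than the codimension of the support. Restriction is therefore also an isomorphism on $\mathbb H^{p+j}(\Omega^{\ge p})$. It follows that $\alpha|_\Sigma$ is not closed.

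By Proposition \ref{average}, $W$ is not an invariant open subset of any normal $H$-variety with a complete geometric quotient. Since $W\subseteq\PP(V\oplus\CC)^s$, condition (c) fails.
\end{proof}

\begin{rem}
Orbits of unipotent groups on affine varieties are closed. For such groups, an affine quotient which identifies two points only when their orbit closures meet is therefore geometric. So for every nontrivial unipotent group, including $(\CC^+)^r$, the categorical quotient in Theorem \ref{thmA} cannot in general be improved to a good quotient. For groups which are neither unipotent nor graded, Theorem \ref{thmC} excludes geometric quotients only. We do not know whether good quotients which are not geometric can always be found for some of these groups.
\end{rem}

\section{Examples}

\begin{ex}
Let $a\in\CC^+$ act on $X=\PP^3$, with coordinates $x_1,x_2,y_1,y_2$, by $y_i\mapsto y_i+ax_i$. Then $X^s$ is the complement of the line $x_1=x_2=0$, and it is a principal bundle over a rational surface. All regular functions on $X^s$ are constant, so the class of this bundle in $H^1(X^s/\CC^+,\calo)$ is nonzero. A nonsingular projective rational surface has $H^1(\calo)=0$. So by Proposition \ref{average}, condition (c) fails already for this action.
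\end{ex}

\begin{ex}
Add a fixed coordinate $x_0$ to the previous example, so that $X=\PP^4$. Let $\CC^*$ act with weight $-\delta$ on the $x_i$ and weight $1-\delta$ on the $y_i$, where $0<\delta<1/2$ is rational. This gives an action of the graded group $H=\CC^+\rtimes\CC^*$.

The $\CC^+$-invariants are generated by $x_0,x_1,x_2$ and $x_1y_2-x_2y_1$. Hence $X\gq H=\PP^2$ and $X^{ss}=\{x_1y_2\ne x_2y_1\}$. The quotient map misses $[1:0:0]$. Moreover the point $[1:0:0:1:0]$ is stable for every nontrivial one-parameter subgroup of $H$, but it is not semistable. So the blow-up in Theorem \ref{thmB} cannot be omitted, even for small $\delta$, and the statements in \cite[Remarks 4.18 and 4.19]{Ki} require either a modification or an extra hypothesis such as that of \cite{BDHK2}.
\end{ex}

\begin{ex}
The automorphism group of $\PP(1,1,2)$ is graded \cite[\S5]{Ki}. So Theorem \ref{thmB} applies to the space of weighted hypersurfaces of any degree, for every twist of the linearisation with a nonempty stable set. The moduli space of all the stable hypersurfaces is then open in a projective orbit space, whose only singularities are finite quotient singularities. On the other hand, Theorem \ref{thmC} shows that there is no such general result for the groups $\CC^n\rtimes SL(n;\CC)$, or for $(\CC^+)^2\rtimes\CC^*$ with weights of opposite signs.
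\end{ex}

\end{document}
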